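\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\sumh}{\sideset{}{^h}\sum}
\newcommand{\sumb}{\sideset{}{^\flat}\sum}
\newcommand{\sums}{\sideset{}{^*}\sum}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Hk}{\mathcal H_k}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\fT}{\mathfrak T}
\newcommand{\fD}{\mathfrak D}
\newcommand{\one}{\mathbf 1}
\newcommand{\bfrac}[2]{\left(\frac{#1}{#2}\right)}

\begin{document}

\title[Symmetric cube $L$-functions in a large orthogonal family]{Non-vanishing of symmetric cube $L$-functions in a large orthogonal family}
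\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the symmetric cube $L$-functions of the holomorphic newforms of fixed even weight and square-free level $q\asymp Q$. Assuming GRH, we evaluate their twisted first moment with a power saving. We deduce that a positive proportion of them do not vanish at the central point, and that a positive proportion have a simple zero there. The moment involves Hecke eigenvalues at integers of size $Q^{9/2}$, beyond the range $Q^4$ in which switching the level is effective. The main new ingredient is that Poisson summation in two variables, one of which is the level, turns the relevant Kloosterman sums into the coefficients of $1/L(s,E)$ for elliptic curves $E$ with a point of order three.
\end{abstract}

\maketitle

\section{Introduction}

According to the heuristics of Katz and Sarnak \cite{KaSa}, almost every member of an orthogonal family of $L$-functions should vanish at the central point to the least order that its root number allows. Analytic approaches to this prediction, whether by low-lying zeros or by moments, rest on averaging Dirichlet coefficients over the family. The larger the conductors are, the longer is the range of coefficients that must be averaged.

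For holomorphic newforms of square-free level $q$, Iwaniec, Luo and Sarnak \cite{ILS} averaged the Hecke eigenvalues at primes up to $q^{2-\epsilon}$, assuming the Generalized Riemann Hypothesis (GRH). Baluyot, Chandee and Li \cite{BCL} added an average over $q\asymp Q$ and reached $Q^{4-\epsilon}$ by passing to a complementary level. With the root number inserted, Chandee, Li and Milinovich \cite{CLM} reached $Q^{3-\epsilon}$. In both cases the range ends where the transformation ceases to lower the conductor.

In this paper we solve a problem in the same family which lies beyond both ranges. The symmetric cube $L$-function of a newform $f$ of square-free level $q$ has conductor $q^3$, and its $h$-th coefficient is essentially $\lambda_f(h^3)$. Its central value therefore involves $\lambda_f(n)$ for $n$ as large as $Q^{9/2}$, just as the ninth power of $L(\frac12,f)$ does.

We now fix notation. Let $k\ge2$ be a fixed even integer. Let $\Hk(q)$ be the set of normalized newforms of weight $k$ for $\Gamma_0(q)$, with Hecke eigenvalues $\lambda_f(n)$ scaled so that $|\lambda_f(p)|\le2$. For $p\nmid q$ write $\lambda_f(p)=\alpha_f(p)+\alpha_f(p)^{-1}$. When $q$ is square-free,
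\[
L(s,\sym^3f)=\prod_{p\mid q}\Big(1-\frac{\lambda_f(p)^3}{p^s}\Big)^{-1}\prod_{p\nmid q}\prod_{j=0}^3\Big(1-\frac{\alpha_f(p)^{3-2j}}{p^s}\Big)^{-1}.
\]
This is an entire automorphic $L$-function, by work of Kim and Shahidi \cite{KSh1,KSh2}. Put $\gamma(s)=(2\pi)^{-2s}\Gamma(s+\frac{k-1}2)\Gamma(s+\frac{3k-3}2)$, and let $\eta_f=\pm1$ be the eigenvalue of the Fricke involution on $f$. The functional equation (see \cite{CM} for the local factors) is
\begin{equation}\label{eq:FE}
\Lambda_f(z):=q^{3z/2}\frac{\gamma(\frac12+z)}{\gamma(\frac12)}L(\tfrac12+z,\sym^3f)=-\eta_f\Lambda_f(-z).
\end{equation}
We write $\sum^\flat$ for a sum over square-free integers, and
\[
\sumh_{f}c_f=\sum_f\omega_fc_f,\qquad \omega_f=\frac{\Gamma(k-1)}{(4\pi)^{k-1}\|f\|^2},\qquad \|f\|^2=\int_{\Gamma_0(q)\backslash\mathbb H}|f|^2y^{k-2}\,dx\,dy.
\]
By GRH we mean the Riemann Hypothesis for automorphic $L$-functions over $\mathbb Q$ of degree at most four. The number of newforms of square-free level in $[Q,2Q]$ is $\asymp Q^2$, so the following theorem concerns positive proportions of the family.

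\begin{thm}\label{thm:nonvan}
Assume GRH. There is a constant $c_k>0$ such that, for each $r\in\{0,1\}$ and all large $Q$,
\[
\sumb_{Q\le q\le2Q}\#\Big\{f\in\Hk(q):\ \operatorname*{ord}_{s=1/2}L(s,\sym^3f)=r\Big\}\ge c_kQ^2.
\]
\end{thm}

Let $\Psi$ be a fixed smooth function with compact support in $(0,\infty)$, and let $\widetilde\Psi$ be its Mellin transform.

\begin{thm}\label{thm:moment}
Assume GRH. Then
\[
\sumb_q\Psi\bfrac qQ\sumh_{f\in\Hk(q)}L(\tfrac12,\sym^3f)=\frac{\pi^2}{15}\widetilde\Psi(1)\,Q+O\big(Q^{64/65+\epsilon}\big).
\]
\end{thm}

Central values of symmetric cube $L$-functions are connected with algebraic cycles on triple products \cite{BST} and with periods of the cubic theta function \cite{GJR}. Hoffstein, Jung and Lee \cite{HJL} used the latter connection to prove a non-vanishing theorem over $\mathbb Q(\sqrt{-3})$. Very recently, Huang and S\"odergren \cite{HS} evaluated the first moment for Maass forms in the spectral aspect and deduced a quantitative non-vanishing result. For holomorphic forms of large level, the values at $s=1$ were studied in \cite{CM} and the low-lying zeros in \cite{RR}. We know of no earlier evaluation of the central moment over square-free levels. Low-lying zeros do not appear to give Theorem~\ref{thm:nonvan}. Even the full range $Q^4$ would correspond to Fourier support in $(-\frac49,\frac49)$, for which the Fej\'er kernel bounds the average order of vanishing only by $\frac{11}4$.

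Our results have two limitations. As in \cite{BCL,CLM}, GRH is used in an essential way. Moreover, our extension of the range applies to Hecke eigenvalues at cubes, and it does not enlarge the support in the one level density of $L(s,f)$.

Both theorems are deduced in \S\ref{sec:deduce} from the next proposition. An integer $\ell$ is \emph{powerful} if $p\mid\ell$ implies $p^2\mid\ell$, and we put
\[
\sigma_s(m)=\sum_{\substack{\ell h^3=m\\ \ell\text{ powerful}}}(\ell h)^{-s}.
\]

\begin{prop}\label{prop:main}
Assume GRH. Let $m\mid u$ with $u\le Q$, let $|\alpha|\le1/\log Q$, and put $s=\frac12+\alpha$. Then
\begin{multline*}
\sumb_{(q,u)=1}\Psi\bfrac qQ\sumh_{f\in\Hk(q)}\Lambda_f(\alpha)\lambda_f(m)
=Q^{1+3\alpha/2}\,\widetilde\Psi\Big(1+\frac{3\alpha}2\Big)\frac{\gamma(s)}{\gamma(\frac12)}\sigma_s(m)\\
\times\prod_p\Big(1-\frac1p\Big)\Big(\frac1{1-p^{-4s}}+\frac{p-1}{p^2}\cdot\frac{\one_{p\nmid u}}{1-p^{-3-2s}}\Big)+O\big(mQ^{64/65+\epsilon}\big).
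\end{multline*}
\end{prop}

\subsection{Outline of the proof}
We ignore oldforms and coprimality conditions here. The approximate functional equation leads to the sums
\[
\sum_{q\asymp Q}\ \sumh_{f}\ \sum_{h\le Y^+}\frac{\lambda_f(h^3)}{\sqrt h}
\qquad\text{and}\qquad
\sum_{q\asymp Q}\ \sumh_{f}\eta_f\sum_{h\le Y^-}\frac{\lambda_f(h^3)}{\sqrt h},
\]
where $Y^+Y^-=Q^3$. The ranges of \cite{BCL} and \cite{CLM} correspond to $Y^+<Q^{4/3}$ and $Y^-<Q$, which is not enough. We shall treat the second sum for $Y^-$ up to $Q^{2-\epsilon}$, that is, for cubes almost as large as $Q^6$.

By Petersson's formula at the cusps $0$ and $\infty$, the terms $h\asymp H$ of the second sum are roughly
\[
\frac1{\sqrt{QH}}\sum_{c\asymp D}\frac1c\sum_{q\asymp Q}\sum_{h\asymp H}S(h^3\overline q,1;c),\qquad D=\sqrt{H^3/Q}.
\]
We apply Poisson summation modulo $c$ in $h$ and $q$ together. The function $h^3/q$ is homogeneous of degree two, so the complete sum has a phase which is homogeneous of degree one. It therefore counts points on a plane cubic. For the frequencies $(a,b)$ this cubic is
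\[
E_{a,b}:\ y^2+axy-by=x^3,
\]
and the sum becomes essentially
\[
\frac QH\sum_{a\ll(H/Q)^{1/2}}\ \sum_{b\ll(H/Q)^{3/2}}\ \sum_{c\asymp D}\frac{\mu(c)\lambda_{E_{a,b}}(c)}{\sqrt c}.
\]
The modulus of the Kloosterman sum has become the variable of summation in $1/L(s,E_{a,b})$. On GRH the inner sum is $O(Q^\epsilon)$, so the total is $O(Q^{\epsilon}H/Q)$. This is smaller than the main term $Q$ in the range claimed.

Several of the ingredients have precedents. Poisson summation in $h$ alone was applied to such sums by Herman \cite{He}. Young \cite{Yo} used Poisson summation in the opposite direction, to pass from families of elliptic curves to exponential sums. Reciprocals of Hasse--Weil $L$-functions arise in a similar way in the circle method for cubic forms \cite{Ho,HB}. That GRH and a twisted first moment can yield a positive proportion of non-vanishing is known from \cite{LR,DFL}. We use a mollifier of the type in \cite{RS}, and we weight the family by the mollified central value as in \cite{BELP}. Jensen's inequality then lets us avoid a second moment.

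Sections~\ref{sec:prelim} and~\ref{sec:kuz} contain preliminary material. In \S\ref{sec:deduce} we deduce the theorems from Proposition~\ref{prop:main}, and in \S\ref{sec:pet} we reduce that proposition to two estimates. The first is proved in \S\ref{sec:plus} by the complementary level trick of \cite{BCL}. The second, which is the heart of the paper, is proved in \S\ref{sec:minus}.

\section{Notation and Preliminary Results}\label{sec:prelim}

The letter $p$ denotes a prime and $e(x)=e^{2\pi ix}$. The small positive number $\epsilon$ need not be the same at each occurrence. Implied constants may depend on $\epsilon$, $k$ and $\Psi$. Arithmetic functions are taken to vanish at non-integers. We write $\theta=7/64$, so that $|\lambda_g(n)|\le\tau(n)n^\theta$ for every Maass newform $g$ \cite{KimS}.

\subsection{Approximate orthogonality}
For $f\in S_k(M)$ write $f(z)=\sum a_f(n)n^{(k-1)/2}e(nz)$, and let $W_M$ be the Fricke involution. With $f$ running over an orthogonal basis of $S_k(M)$, put
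\[
\Delta^+_M(n)=\sumh_fa_f(n)\overline{a_f(1)},\qquad \Delta^-_M(n)=\sumh_fa_{f|W_M}(n)\overline{a_f(1)}.
\]
Let $\delta^+(n)=\one_{n=1}$ and $\delta^-(n)=0$. Petersson's formula for the pairs of cusps $(\infty,\infty)$ and $(0,\infty)$ is as follows; see \cite{DI}, and \cite{KY} for the Kloosterman sums.

\begin{lem}\label{lem:pet}
For $M\ge2$ and $n\ge1$,
\begin{align*}
\Delta_M^+(n)&=\delta^+(n)+2\pi i^{-k}\sum_{c\ge1}\frac{S(n,1;cM)}{cM}J_{k-1}\bfrac{4\pi\sqrt n}{cM},\\
\Delta_M^-(n)&=2\pi i^{-k}\sum_{(c,M)=1}\frac{S(n\overline M,1;c)}{c\sqrt M}J_{k-1}\bfrac{4\pi\sqrt n}{c\sqrt M}.
\end{align*}
\end{lem}

We shall use the standard facts
\begin{equation}\label{eq:J}
(\xi\partial_\xi)^jJ_{k-1}(\xi)\ll_j(1+\xi)^j\min(\xi,\xi^{-1/2}),\qquad
J_{k-1}(\xi)=\xi^{-1/2}\sum_\pm e^{\pm i\xi}w_\pm(\xi),
\end{equation}
where $w_\pm^{(j)}(\xi)\ll_j\xi^{-j}$ for $\xi\gg1$.

Next we isolate the newform sums
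\[
\Delta_q^{*+}(n)=\sumh_{f\in\Hk(q)}\lambda_f(n),\qquad \Delta_q^{*-}(n)=\sumh_{f\in\Hk(q)}\eta_f\lambda_f(n),
\]
with no coprimality condition on $n$. On arithmetic functions with $F(n)\ll n^\epsilon$, define
\[
(T_vF)(n)=\sum_{t\mid(n,v)}F(nv/t^2),\qquad(\iota_bF)(n)=\sqrt b\,F(n/b).
\]
For square-free $L$ and $v\mid L^\infty$, let $b^+$ be the product of the primes that divide $v$ to an odd power, and let $b^-=L/b^+$. Put
\begin{equation}\label{eq:U}
U_L^\pm=\frac1L\sum_{v\mid L^\infty}\frac{(-1)^{\Omega(v)}}{\sqrt v}\,\iota_{b^\pm}T_v .
\end{equation}
Operators belonging to different primes commute, and $U_L^\pm=\prod_{p\mid L}U_p^\pm$.

\begin{lem}\label{lem:new}
If $q$ is square-free, then $\Delta_q^{*\pm}=\sum_{LM=q}\mu(L)U_L^\pm\Delta_M^\pm$.
\end{lem}

\begin{proof}
The space $S_k(q)$ is the orthogonal sum, over $LM=q$ and $g\in\Hk(M)$, of the spaces spanned by $g|_t(z)=t^{k/2}g(tz)$ with $t\mid L$. We have $a_{g|_t}=\iota_t\lambda_g$ and $(g|_t)|W_q=\eta_g\,g|_{L/t}$. By \cite[Lemma 2.4]{ILS}, the Gram matrix of the $g|_t$ is
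\[
\|g\|^2\bigotimes_{p\mid L}(p+1)\begin{pmatrix}1&\varrho_p\\ \varrho_p&1\end{pmatrix},\qquad\varrho_p=\frac{\sqrt p\,\lambda_g(p)}{p+1},
\]
where $\|g\|$ is taken at level $M$. Since $a_{g|_t}(1)=\one_{t=1}$, inverting this matrix shows that the contributions of $g$ to $\Delta_q^+$ and $\Delta_q^-$ are
\[
\omega_g\prod_{p\mid L}\frac{1-\varrho_p\iota_p}{(p+1)(1-\varrho_p^2)}\,\lambda_g
\qquad\text{and}\qquad
\omega_g\eta_g\prod_{p\mid L}\frac{\iota_p-\varrho_p}{(p+1)(1-\varrho_p^2)}\,\lambda_g .
\]
For $p\mid L$ we have $T_{p^j}\lambda_g=\lambda_g(p^j)\lambda_g$ and
\[
\frac1p\sum_{j\ge0}(\pm1)^j\frac{\lambda_g(p^j)}{p^{j/2}}=\frac{1\pm\varrho_p}{(p+1)(1-\varrho_p^2)}.
\]
The two contributions are therefore $\omega_gU_L^+\lambda_g$ and $\omega_g\eta_gU_L^-\lambda_g$. Thus $\Delta_q^\pm=\sum_{LM=q}U_L^\pm\Delta_M^{*\pm}$, and M\"obius inversion gives the lemma.
\end{proof}

\subsection{The Dirichlet series of the symmetric cube}

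\begin{lem}\label{lem:series}
For $q$ square-free, $f\in\Hk(q)$ and $\re s>1$,
\[
L(s,\sym^3f)=\sum_{\substack{(r\ell,q)=1\\ \ell\text{ \rm powerful}}}\ \sum_{h\ge1}\frac{\lambda_f(\ell h^3)}{(r^4\ell h)^s}.
\]
\end{lem}

\begin{proof}
We compare Euler factors, those at $p\mid q$ being equal by definition. For $p\nmid q$ put $X=p^{-s}$, $\alpha=\alpha_f(p)$ and $\beta=1/\alpha$. Summing geometric series gives
\[
\sum_{\substack{i,j\ge0\\ i\ne1}}\lambda_f(p^{i+3j})X^{i+j}=\frac1{\alpha-\beta}\Big(\frac{\alpha(1-\alpha X+\alpha^2X^2)}{(1-\alpha X)(1-\alpha^3X)}-\frac{\beta(1-\beta X+\beta^2X^2)}{(1-\beta X)(1-\beta^3X)}\Big),
\]
interpreted by continuity if $\alpha=\beta$. The polynomial $\alpha(1-\alpha X+\alpha^2X^2)(1-\beta X)(1-\beta^3X)$ equals
\[
\alpha-\lambda_f(p^2)X+\lambda_f(p^3)X^2-\lambda_f(p^2)X^3+\beta X^4 .
\]
Hence the sum is $1-X^4$ times the Euler factor of $L(s,\sym^3f)$.
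\end{proof}

\subsection{Some consequences of GRH}
Let $L(s)$ be an entire automorphic $L$-function of degree at most four and analytic conductor $\mathfrak q\ge2$. On GRH,
\begin{equation}\label{eq:lind}
L(s)^{\pm1}\ll(\mathfrak q|s|)^\epsilon\qquad(\re s\ge\tfrac12+\epsilon).
\end{equation}
This follows from Littlewood's argument \cite[\S14.2]{Ti}, which does not need the Ramanujan conjecture; see also \cite{Chi}.

\begin{lem}\label{lem:cubes}
Assume GRH. Let $g$ be a holomorphic or Maass cuspidal newform of level $N$ and trivial nebentypus, with weight or spectral parameter $t_g$. For positive integers $\ell$ and $t$, the series $\sum_h\lambda_g(\ell h^3/t)h^{-s}$ continues holomorphically to $\re s>\frac12$. For $\re s\ge\frac12+\epsilon$ it is
\[
\ll\ell^\theta\big(\ell tN(1+|t_g|)|s|\big)^\epsilon .
\]
The factor $\ell^\theta$ may be omitted if $g$ is holomorphic.
\end{lem}

\begin{proof}
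The function $L(s,\sym^3g)$ is automorphic \cite{KSh2}, with analytic conductor bounded by a power of $2N(1+|t_g|)$. It is entire if $g$ is not dihedral \cite{KSh1}. If $g$ is induced from a character $\chi$ of a quadratic field, it equals $L(s,\chi^3)L(s,g)$. The restriction of $\chi^3$ to the ideles of $\mathbb Q$ is then the quadratic character of the field, so this product is also entire.

Our series has an Euler product. With $X=p^{-s}$, its factor at $p\nmid\ell tN$ is
\[
\sum_{j\ge0}\lambda_g(p^{3j})X^j=L_p(s,\sym^3g)\big(1-\lambda_g(p^2)X^2+\lambda_g(p)X^3\big).
\]
The product of the last factors is $\ll\sum_n|\lambda_g(n)|^2n^{-1-2\epsilon}\ll(N(1+|t_g|))^\epsilon$, by Iwaniec's bound for the Rankin--Selberg sum \cite{Iw}. At $p\mid\ell tN$, with $p^i\,\|\,\ell$, the Euler factor is $\ll(i+1)p^{i\theta}$ since $3\theta<\frac12$, and $|L_p(s,\sym^3g)^{-1}|\le16$. The lemma now follows from \eqref{eq:lind}. For holomorphic $g$ we may replace $\theta$ by $0$.
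\end{proof}

The next lemma is a form of Soundararajan's inequality \cite{So}. For $x\ge3$ let
\[
w(n)=n^{-1/\log x}\max\Big(0,\frac{\log(x/n)}{\log x}\Big),
\]
and write $\log L(s,\sym^3f)=\sum_{p,j}c_f(p^j)/(jp^{js})$.

\begin{lem}\label{lem:sound}
Assume GRH. For $q$ square-free, $f\in\Hk(q)$ and $\sigma_0=\frac12+\frac1{\log x}$,
\[
\log L(\sigma_0,\sym^3f)\le\sum_{p,j}\frac{c_f(p^j)w(p^j)}{jp^{j/2}}+O\bfrac{\log2q}{\log x}.
\]
\end{lem}

\begin{proof}
Evaluate $\frac1{2\pi i}\int_{(2)}\frac{L'}L(\sigma+z)x^zz^{-2}\,dz$ by residues, and integrate over $\sigma\ge\sigma_0$. This shows that $\log L(\sigma_0)$ minus the sum in the lemma equals
\[
\frac1{\log x}\Big(-\frac{L'}L(\sigma_0)+\sum_\rho\int_{\sigma_0}^\infty\frac{x^{\rho-\sigma}}{(\rho-\sigma)^2}\,d\sigma+O(1)\Big),
\]
where $\rho$ runs over the non-trivial zeros. Let $F=\sum_\rho(\sigma_0-\frac12)|\sigma_0-\rho|^{-2}\ge0$. Then $\frac{L'}L(\sigma_0)=F+O(\log2q)$, while the sum over $\rho$ is at most $F/e$ in absolute value.
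\end{proof}

\section{Kuznetsov's formula}\label{sec:kuz}

Let $u$ run over orthonormal bases of the Maass cusp forms, and of the holomorphic cusp forms of all even weights, for $\Gamma_0(N)$. Let $t_u$ denote the spectral parameter or the weight, and put $\theta_u=|\operatorname{Im}t_u|\le\frac14$. We normalize Fourier coefficients by
\begin{align*}
u(z)&=\sqrt{\cosh\pi t_u}\sum_{n\ne0}\frac{\rho_u(n)}{\sqrt{|n|}}W_{0,it_u}(4\pi|n|y)e(nx)&&\text{for Maass forms},\\
u(z)&=\frac1{\sqrt{\Gamma(t_u)}}\sum_{n\ge1}\frac{\rho_u(n)}{\sqrt n}(4\pi n)^{t_u/2}e(nz)&&\text{for holomorphic forms}.
\end{align*}
The coefficients $\rho_{\mathfrak c,t}(n)$ of the Eisenstein series $E_{\mathfrak c}(z,\frac12+it)$ are normalized like those of Maass forms. We quote the formula from \cite{DI}; see also \cite[\S3]{BCL}.

\begin{lem}\label{lem:kuz}
For $\phi$ smooth and compactly supported in $(0,\infty)$,
\[
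\sum_{N\mid c}\frac{S(n,1;c)}c\phi\bfrac{4\pi\sqrt n}c=\sum_u\overline{\rho_u(1)}\rho_u(n)\widehat\phi(t_u)+\frac1{4\pi}\sum_{\mathfrak c}\int_{\mathbb R}\overline{\rho_{\mathfrak c,t}(1)}\rho_{\mathfrak c,t}(n)\widehat\phi(t)\,dt .
\]
Here $\widehat\phi(t)=\int_0^\infty B_t(\xi)\phi(\xi)\,d\xi/\xi$. Up to a factor of constant modulus, $B_t=J_{t-1}$ for holomorphic forms, and $B_t=(J_{2it}-J_{-2it})/\sinh\pi t$ otherwise.
\end{lem}

A crude bound for the transforms is enough for us.

\begin{lem}\label{lem:transform}
If $\phi$ is supported on $\xi\asymp X$ and $(\xi\partial_\xi)^j\phi\ll_j(1+X)^j$ for all $j\geq0$, then for every $A\ge0$,
\[
\widehat\phi(t)\ll_A(1+|\log X|)\big(1+X^{-2|\operatorname{Im}t|}\big)\Big(1+\frac{|t|}{1+X}\Big)^{-A}.
\]
\end{lem}

\begin{proof}
The operator $(\xi\partial_\xi)^2+\xi^2$ is symmetric for $d\xi/\xi$ and multiplies $J_\nu$ by $\nu^2$. By applying it repeatedly, we reduce to showing that $B_t(\xi)\ll(1+|\log\xi|)(1+\xi^{-2|\operatorname{Im}t|})$. This is clear for $J_{t-1}$. In the other case $B_t(\xi)$ is a constant multiple of $\int_0^\infty\cos(\xi\cosh v)\cos(2tv)\,dv$. We bound the range $v\le\log(2+2/\xi)$ trivially. In the remaining range we use the second derivative test if $t$ is real, and the first derivative test if $t$ is imaginary.
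\end{proof}

\begin{lem}\label{lem:eis}
Write $N=N_1N_2^2$ with $N_1$ square-free. Then
\[
\sum_{\mathfrak c}|\rho_{\mathfrak c,t}(1)\rho_{\mathfrak c,t}(n)|\ll N_1^{-1}\big(nN(1+|t|)\big)^\epsilon .
\]
\end{lem}

\begin{proof}
The cusps are indexed by a divisor $b$ of $N$ and a reduced residue modulo $w=(b,N/b)$. Write $b=b_0b'$, where $b_0$ is the largest divisor of $b$ prime to $N/b$. By the formula of Kiral and Young \cite[Theorem 3.4]{KY}, recorded in \cite[\S8.1]{BCL}, the coefficient $\rho_{\mathfrak c,t}(n)$ vanishes unless $n=mb'/w$ for an integer $m$. In that case it is
\[
\ll\bfrac w{Nb}^{1/2}\frac{b'}w\,(m,b_0)\,n^\epsilon\max_\chi\Big|\frac{\tau(\chi)}{L(1+2it,\chi^2\chi_0)}\Big|\ll\frac{b'(m,b_0)}{\sqrt{Nb}}\big(nN(1+|t|)\big)^\epsilon .
\]
Here $\chi$ has modulus dividing $w$, $\tau(\chi)$ is its Gauss sum, and $\chi_0$ is principal modulo $N/b$. Apart from the $\epsilon$-power, the bound is at most $\sqrt{b/N}$ in general, and at most $w/\sqrt{Nb}$ for $n=1$. Each $b$ thus contributes at most $w^2/N\le1/N_1$.
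\end{proof}

\subsection{Oldforms and newforms}
We use the bases of Blomer and Mili\'cevi\'c \cite[Lemma 9]{BM}. Let $N=N_0L$, and let $g$ be a newform of level $N_0$ with norm one at that level. The space generated by $g$ at level $N$ has an orthonormal basis of $\tau(L)$ forms
\begin{equation}\label{eq:old}
u=L^{-1/2}\sum_{t\mid L}\xi_u(t)\,g|_t,\qquad\xi_u(t)\ll L^\epsilon,\qquad\rho_{g|_t}(n)=\rho_g(1)\sqrt t\,\lambda_g(n/t).
\end{equation}
Here we have used that $\Gamma_0(N)$ has index at least $L$ in $\Gamma_0(N_0)$. Theorems 2 and 5 of \cite{DI}, applied to a sequence with one term, give
\begin{equation}\label{eq:DI}
\sum_{\substack{g\text{ of level }N_0\\ |t_g|\le T}}N_0^{2\theta_g}|\rho_g(1)|^2\ll T^2\qquad(T\ge1).
\end{equation}

\begin{lem}\label{lem:spec}
Assume GRH, and let $\ell$ and $N$ be positive integers.
\begin{enumerate}
\item For $T\ge1$ and $\re s=\frac12+\epsilon$, with the inner sum continued analytically,
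\[
\sum_{|t_u|\le T}N^{2\theta_u}|\rho_u(1)|\,\Big|\sum_h\frac{\rho_u(\ell h^3)}{h^s}\Big|\ll\ell^\theta T^2(\ell NT|s|)^\epsilon .
\]
\item We have $\Delta_N^\pm(n)\ll(nN)^\epsilon$. If $H\ge1$, and $V$ is supported in $[\frac12,2]$ with $V^{(j)}\ll_j1$, then
\[
\sum_h\frac{\Delta_N^\pm(\ell h^3)}{\sqrt h}V\bfrac hH\ll(\ell NH)^\epsilon .
\]
\end{enumerate}
\end{lem}

\begin{proof}
We suppress $\epsilon$-powers. By \eqref{eq:old} and Lemma~\ref{lem:cubes}, $\rho_u(1)\ll L^{-1/2}|\rho_g(1)|$, and the series in (1) is $\ll\ell^\theta|\rho_g(1)|$. Since $N^{2\theta_u}\le N_0^{2\theta_g}L^{1/2}$, part (1) follows from \eqref{eq:DI}. For (2) we argue in the same way in weight $k$, using Deligne's bound and Mellin inversion. The argument covers $\Delta_N^-$ because $W_N$ permutes the forms $g|_t$ up to sign.
\end{proof}

\section{Proof of Theorems \ref{thm:nonvan} and \ref{thm:moment}}\label{sec:deduce}

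Theorem~\ref{thm:moment} is the case $\alpha=0$, $m=u=1$ of Proposition~\ref{prop:main}. Indeed, the Euler factor is then $(1+p^{-2})^{-1}$, and $\zeta(4)/\zeta(2)=\pi^2/15$.

For Theorem~\ref{thm:nonvan}, take a non-zero $\Psi$ supported in $[1,2]$ with $0\le\Psi\le1$. Let $K_0$ be a large integer, let $\kappa>0$ be small in terms of $K_0$, and put $x=Q^\kappa$. In this section implied constants do not depend on $K_0$ or $\kappa$, and $Q$ is large in terms of both. Define
\[
\Lambda_f^+=\Lambda_f(0),\qquad\Lambda_f^-=\Lambda_f'(0)/\log Q .
\]
By \eqref{eq:FE} and GRH, $\Lambda_f(z)=cz^r\prod_{t}(1+z^2/t^2)$, where $c>0$, $r$ is the order of vanishing, and $t$ runs over the positive ordinates of the zeros. Hence
\begin{equation}\label{eq:pos}
0\le\Lambda_f^\pm\le\Lambda_f(1/\log x).
\end{equation}
Also $\Lambda_f^+>0$ exactly when $r=0$, and $\Lambda_f^->0$ exactly when $r=1$.

\subsection{The mollifier}
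For $p\nmid q$ put
\[
a(p)=\lambda_f(p^3),\qquad b(p)=\tfrac12w(p^2)\big(\lambda_f(p^6)-\lambda_f(p^4)+\lambda_f(p^2)\big)-\lambda_f(p^2).
\]
For $p\mid q$ put $a(p)=0$ and $b(p)=\frac12$. For each $j\ge1$ with $x^{e^{1-j}}\ge2$, let $I_j=(x^{e^{-j}},x^{e^{1-j}}]$ and
\[
P_j=\sum_{p\in I_j}\frac{a(p)w(p)}{\sqrt p},\qquad R_j=\sum_{p\in I_j}\frac{b(p)}p .
\]
Note that $\sum_{p\in I_j}1/p\ll1$.

For $p\nmid q$ we have $c_f(p)=a(p)$ and $c_f(p^2)=\lambda_f(p^6)-\lambda_f(p^4)+\lambda_f(p^2)-1$. The ramified primes and the higher prime powers contribute $O(1)$ in Lemma~\ref{lem:sound}. Further, $q\omega_f\asymp1/L(1,\sym^2f)$ by \cite[Lemma 2.5]{ILS}, and GRH gives $\log L(1,\sym^2f)=\sum_{p\le x,\,p\nmid q}\lambda_f(p^2)/p+O(1)$. Combining these facts with \eqref{eq:pos}, we obtain
\begin{equation}\label{eq:upper}
\log(Q\omega_f\Lambda_f^\pm)\le\sum_j(P_j+R_j)-\tfrac12\log\log x+O(1/\kappa).
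\end{equation}

Let $E_n(t)=\sum_{i\le n}t^i/i!$. For real $t$ and even $n$ we have
\begin{equation}\label{eq:En}
0<E_n(t)\le e^{|t|},\qquad|E_n(t)-e^t|\le2^{-n}e^{2|t|}.
\end{equation}
Using the second bound for $|t|\le n/10$ and the first otherwise, we get
\begin{equation}\label{eq:logE}
t+\log E_n(-t)\le(0.7)^n+20t^2/n .
\end{equation}
Our mollifier is
\[
\M=\prod_j\M_j,\qquad\M_j=E_{n_j}(-P_j),\qquad n_j=2K_0j^2 .
\]

\subsection{Mollified moments}
We express the main term of Proposition~\ref{prop:main} as an expectation. Independently for each $p$, declare that $p\mid q$ with probability $\pi_p=(p-1)/(p^2+p-1)$. In that case let $\lambda(p)=\pm p^{-1/2}$ with equal probabilities. Otherwise let $\lambda(p)$ have the Sato--Tate distribution. This defines random Euler factors $L_p(s)$ of the symmetric cube, and makes $P_j$, $R_j$ and $\M$ into random variables.

The $\lambda(p^i)$ are orthonormal for the Sato--Tate measure, so the local identity in Lemma~\ref{lem:series} gives
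\[
\E\big[\one_{p\nmid q}\lambda(p^i)L_p(s)\big]=\frac{(1-\pi_p)\sigma_s(p^i)}{1-p^{-4s}},\qquad
\E\big[\one_{p\mid q}L_p(s)\big]=\frac{p-1}{p^2}\cdot\frac{1-\pi_p}{1-p^{-3-2s}} .
\]
Let $\mathcal G$ be one of $\M$, $\M P_j^2$ and $\M R_j$. Since $\sum n_je^{-j}\ll K_0$, the Hecke relations express $\mathcal G$ as a linear combination of the functions $\one_{(q,u)=1}\lambda_f(m)$ with $m\mid u$ and $u\le x^{O(K_0)}$. The absolute values of the coefficients have sum $x^{O(K_0)}$. If $\kappa$ is small enough, Proposition~\ref{prop:main} therefore gives, for $|\alpha|\le1/\log Q$,
\begin{equation}\label{eq:model}
\sumb_q\Psi\bfrac qQ\sumh_f\Lambda_f(\alpha)\mathcal G=Q^{1+3\alpha/2}C(\alpha)\,\E\Big[\mathcal G\prod_{p\le x}L_p(\tfrac12+\alpha)\Big]+O(Q^{0.99}).
\end{equation}
Here
\[
C(\alpha)=\widetilde\Psi\Big(1+\frac{3\alpha}2\Big)\frac{\gamma(\frac12+\alpha)}{\gamma(\frac12)}\prod_p\frac{1-1/p}{1-\pi_p}\prod_{p>x}\E L_p(\tfrac12+\alpha)
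\]
is holomorphic and bounded for $|\alpha|\le\frac1{10}$, and $C(0)\asymp1$.

The expectation in \eqref{eq:model} is a product over $j$ of factors
\[
Z_j(\alpha;Y)=\E\Big[Y\M_j\prod_{p\in I_j}L_p(\tfrac12+\alpha)\Big],\qquad Y\in\{1,P_j^2,R_j\}.
\]
Let $|\alpha|\le e^j/(100\log x)$. For $p\in I_j$ we have $\log L_p(\frac12+\alpha)=a(p)p^{-1/2-\alpha}+O(1/p)$ and $\E a(p)=0$. So each fixed moment of $e^{|P_j|}$ and of $\prod_{p\in I_j}|L_p(\frac12+\alpha)|$ is $O(1)$. H\"older's inequality and Cauchy's estimate give
\begin{equation}\label{eq:Zj}
Z_j(0;Y)\ll\|Y\|_2,\qquad Z_j'(0;Y)\ll\|Y\|_2\,e^{-j}\log x .
\end{equation}
Here $\|P_j^2\|_2\ll1$. Since $b(p)\ll1$ and $\E b(p)\ll1/p$, we also have
\[
\sum_j\|R_j\|_2\ll\sum_j\Big(\sum_{p\in I_j}p^{-2}\Big)^{1/2}\ll1 .
\]

By \eqref{eq:En}, $Z_j(0;1)$ differs by $O(2^{-n_j})$ from the product over $p\in I_j$ of the positive numbers
\[
\E\big[L_p(\tfrac12)e^{-a(p)w(p)/\sqrt p}\big]=\exp\Big(\frac{\frac12w(p)^2-w(p)}p+O(p^{-3/2})\Big).
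\]
We have $w(p)=1+O(\log p/\log x)$. Hence, once $K_0$ is large enough,
\begin{equation}\label{eq:Zprod}
Z_j(0;1)\asymp1,\qquad\prod_jZ_j(0;1)\asymp(\log x)^{-1/2}.
\end{equation}

We use \eqref{eq:model} at $\alpha=0$, and we also differentiate it there by Cauchy's formula. For $\mathcal G=\M$, the logarithmic derivative of the main term is $(\frac32+O(\kappa))\log Q$, by \eqref{eq:Zj} and \eqref{eq:Zprod}. For either sign, and for $Y=P_j^2$ or $R_j$, we conclude that
\begin{gather}
S^\pm:=\sumb_q\Psi\bfrac qQ\sumh_f\Lambda_f^\pm\M\asymp\frac Q{\sqrt{\log x}},\label{eq:S}\\
\frac1{S^\pm}\sumb_q\Psi\bfrac qQ\sumh_f\Lambda_f^\pm\M Y\ll\|Y\|_2+Q^{-1/200}.\label{eq:SY}
\end{gather}

\subsection{Conclusion of the proof}
The numbers $\nu(f)=\Psi(q/Q)\omega_f\Lambda_f^\pm\M/S^\pm$ are non-negative and have sum one. Let $\mathcal N$ be the set where they are positive. By \eqref{eq:upper}, \eqref{eq:logE} and \eqref{eq:S}, for $f\in\mathcal N$,
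\[
\log\nu(f)\le-2\log Q+\sum_j\Big(\frac{20P_j^2}{n_j}+R_j\Big)+O(1/\kappa).
\]
There are $O(\log\log Q)$ values of $j$, so \eqref{eq:SY} shows that the sum over $j$ has $\nu$-average $O(1)$. Jensen's inequality now gives
\[
\log\#\mathcal N\ge-\sum_{f\in\mathcal N}\nu(f)\log\nu(f)\ge2\log Q-O(1/\kappa).
\]
Every form in $\mathcal N$ has $r=0$ for the sign $+$, and $r=1$ for the sign $-$. This proves Theorem~\ref{thm:nonvan}. \qed

\section{Applying Petersson's formula}\label{sec:pet}

It remains to prove Proposition~\ref{prop:main}. We first state the two estimates on which it depends. Let $G$ be a smooth function supported in a fixed compact subset of $(0,\infty)^2$, each of whose partial derivatives is $O(1)$. Let $d$ and $\ell$ be arbitrary positive integers, let $H\ge1$, and let $K$ be larger than a constant depending on the compact set. Put $\cQ=2d\ell HK$ and
\[
\cS^\pm(d,\ell;K,H)=\sum_{n,h}G\Big(\frac nK,\frac hH\Big)\frac{\Delta_{dn}^\pm(\ell h^3)-\delta^\pm(\ell h^3)}{\sqrt h}.
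\]
Lemma~\ref{lem:spec} bounds this by $\cQ^\epsilon K$, and we need a power saving.

\begin{prop}\label{prop:plus}
On GRH, $\cS^+(d,\ell;K,H)\ll\cQ^\epsilon\big(\ell H^{9/4}K^{-3/2}+\ell^{1/2}H^{5/4}K^{-1/2}\big)$.
\end{prop}

\begin{prop}\label{prop:minus}
On GRH, $\cS^-(d,\ell;K,H)\ll\cQ^\epsilon\big(\ell^{1/2}HK^{-1}+(\ell HK)^{1/4}+K^{2/3}\big)$.
\end{prop}

\subsection{An unbalanced approximate functional equation}
Let $R=Q^{11/26}$ and $Y^\pm=Q^{3/2}R^{\mp1}$, so that $Y^+=Q^{14/13}$ and $Y^-=Q^{25/13}$. Define
\[
V^\pm(q,n)=\frac1{2\pi i}\int_{(2)}\bfrac{q^{3/2}}n^{z\pm\alpha}\frac{\gamma(\frac12+z\pm\alpha)}{\gamma(\frac12)}R^{\mp z}e^{z^2}\frac{dz}z .
\]
For $q\asymp Q$ and $n\gg1$, moving the contour gives
\begin{equation}\label{eq:V}
(q\partial_q)^i(n\partial_n)^jV^\pm(q,n)\ll_{i,j,A}Q^\epsilon(1+n/Y^\pm)^{-A}.
\end{equation}
Shift the contour in $\int_{(2)}\Lambda_f(\alpha+z)R^{-z}e^{z^2}\,dz/z$ to $\re z=-2$, and use \eqref{eq:FE} and Lemma~\ref{lem:series}. This shows that the left side of Proposition~\ref{prop:main} is $\Sigma^+-\Sigma^-$, where
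\begin{equation}\label{eq:Sigma}
\Sigma^\pm=\sum_{\substack{r,\ell\\ \ell\text{ powerful}}}\frac1{r^2\sqrt\ell}\sumb_{(q,ur\ell)=1}\Psi\bfrac qQ\sum_h\frac{V^\pm(q,r^4\ell h)}{\sqrt h}(T_m\Delta_q^{*\pm})(\ell h^3).
\end{equation}
We insert Lemma~\ref{lem:new} and write $\Delta_M^\pm=\delta^\pm+(\Delta_M^\pm-\delta^\pm)$.

\subsection{The diagonal terms}
These occur only in $\Sigma^+$. They are obtained by replacing $\Delta_q^{*+}$ with $\delta_q^*=\prod_{p\mid q}(1-U_p^+)\delta^+$. Since $T_v\delta^+$ is the indicator function of $v$, we find from \eqref{eq:U} that $\delta_q^*(n)=\frac{\varphi(q)}qn^{-1/2}$ if $n$ is a square dividing $q^\infty$, and $\delta_q^*(n)=0$ otherwise. As $(m,q)=1$, we have $(T_m\delta_q^*)(n)=\delta_q^*(n/m)$. Hence
\[
\sum_{\substack{(r\ell,q)=1\\ \ell\text{ powerful}}}\sum_h\frac{(T_m\delta_q^*)(\ell h^3)}{(r^4\ell h)^s}=\zeta(4s)\sigma_s(m)\prod_{p\mid q}\Big(1-\frac1p\Big)\frac{1-p^{-4s}}{1-p^{-3-2s}}\qquad(\re s>\tfrac14).
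\]
We move the contour in $V^+$ to $\re z=-\frac15$, where the integral contributes $O(Q^{4/5})$. The residue at $z=0$ is
\[
\frac{\gamma(s)}{\gamma(\frac12)}\zeta(4s)\sigma_s(m)\sumb_{(q,u)=1}\Psi\bfrac qQq^{3\alpha/2}\prod_{p\mid q}\Big(1-\frac1p\Big)\frac{1-p^{-4s}}{1-p^{-3-2s}},\qquad s=\tfrac12+\alpha .
\]
The factor at each $p\mid q$ is $1+O(1/p)$. The associated Dirichlet series in $q$ is thus the zeta function times an Euler product which converges absolutely to the right of the half line. By Mellin inversion, the residue is the main term of Proposition~\ref{prop:main} plus $O(Q^{1/2+\epsilon})$.

\subsection{The off-diagonal terms and the proof of Proposition \ref{prop:main}}
Expand $U_L^\pm$ by \eqref{eq:U}, and write $b=b^\pm$. Since $(L,m\ell)=1$, we have $T_m\iota_bT_v=\iota_bT_{mv}$, and $b\mid\ell h^3$ if and only if $b\mid h$. For $t\mid mv$, let $t_*$ be the least positive integer with $t\mid\ell b^2t_*^3$, so that $t_*\le t$. For any $F$ and any rapidly decaying weight $V$,
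\[
\sum_h\frac{V(h)}{\sqrt h}(\iota_bT_{mv}F)(\ell h^3)=\sum_{t\mid mv}\frac1{\sqrt{t_*}}\sum_h\frac{V(h_0h)}{\sqrt h}F(\ell'h^3),
\]
where
\begin{equation}\label{eq:ellprime}
h_0=bt_*\le Lmv,\qquad\ell'=\ell b^2t_*^3\,mv/t^2\le\ell h_0^2\,mv .
\end{equation}
The level $M$ is square-free and prime to $Lur\ell$. We detect this by $\sum_{d\mid M}\beta(d)$. Here $\beta$ is multiplicative, $\beta(p)=-1$ for $p\mid Lur\ell$, $\beta(p^2)=-1$ for the other primes, and $\beta$ vanishes on all other prime powers. Finally we apply a smooth dyadic partition $h\asymp H$. By \eqref{eq:V} we may assume, with negligible error, that
\begin{equation}\label{eq:range}
r^4\ell h_0H\le Q^\epsilon Y^\pm .
\end{equation}
The sum of $r^{-2}\ell^{-1/2}$ over this range is $O(\log Q)$, as $\ell$ is powerful. The off-diagonal part of \eqref{eq:Sigma} is therefore
\begin{equation}\label{eq:off}
\ll Q^\epsilon\max_{r,\ell}\sum_{L\ll Q}\ \sum_{v\mid L^\infty}\ \sum_d\frac{|\beta(d)|}{Lv^{1/2-\epsilon}}\max_{t,H}\Big|\cS^\pm\Big(d,\ell';\frac Q{Ld},H\Big)\Big|,
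\end{equation}
for weights $G$ which satisfy our hypotheses uniformly. Note that $\sum_d|\beta(d)|d^{-1/2-\epsilon}\ll Q^\epsilon$ and $\sum_{v\mid L^\infty}v^{-\epsilon}\ll L^\epsilon$.

Let $Z=Q^{2/65}$. When $Lvd>Z$ we use Lemma~\ref{lem:spec}(2), which needs no lower bound on $K$, to bound $\cS^\pm$ by $(Qv)^\epsilon Q/(Ld)$. These terms contribute $O(Q^{1+\epsilon}Z^{-1/2})$ to \eqref{eq:off}.

When $Lvd\le Z$ we use the two propositions. Apart from factors $Q^\epsilon$, \eqref{eq:ellprime} and \eqref{eq:range} give
\[
H\le Y^\pm,\qquad\ell'H^2\le mv(Y^\pm)^2,\qquad\ell'H\le L(mv)^2Y^\pm .
\]
Since $(Y^+)^{9/4}Q^{-3/2}=Y^-Q^{-1}=Q^{12/13}$, both propositions yield
\[
\cS^\pm\ll mv(Ld)^{3/2}Q^{12/13+\epsilon}.
\]
These terms contribute
\[
\ll mQ^{12/13+\epsilon}\sum_{\substack{Lvd\le Z\\ v\mid L^\infty}}|\beta(d)|(Lv)^{1/2}d^{3/2}\ll mZ^2Q^{12/13+\epsilon}.
\]
Both contributions are $O(mQ^{64/65+\epsilon})$, and Proposition~\ref{prop:main} follows. \qed

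\section{Proof of Proposition \ref{prop:plus}}\label{sec:plus}

Let $C=\sqrt{\ell H^3}/(dK)$. By Lemma~\ref{lem:pet},
\[
\cS^+=2\pi i^{-k}\sum_c\sum_h\frac1{\sqrt h}\sum_n\frac{S(\ell h^3,1;cdn)}{cdn}\,\phi_{h/H}\bfrac{4\pi\sqrt{\ell h^3}}{cdn},
\]
where
\[
\phi_y(\xi)=J_{k-1}(\xi)\,G\big(4\pi Xy^{3/2}/\xi,\,y\big),\qquad X=C/c .
\]
By Weil's bound and \eqref{eq:J}, the terms with $c>\cQ^{10}$ contribute $O(1)$. More precisely they contribute $O(\cQ^{-2})$, which is acceptable. For the other $c$ we follow \cite{BCL} and apply Lemma~\ref{lem:kuz} to the sum over $n$, at the level $N=cd$.

As a function of $y$, the transform $\widehat{\phi_y}(t)$ is supported on $y\asymp1$. We have $1/X\le N/C$ and $|\operatorname{Im}t|\le\frac14$. So \eqref{eq:J} and Lemma~\ref{lem:transform} give
\[
\partial_y^j\widehat{\phi_y}(t)\ll_{j,A}\cQ^\epsilon\min(X,X^{-1/2})\Big(1+\frac{|t|}{1+X}\Big)^{-A}
\]
for real $t$, and the same bound with an extra factor $(1+C^{-1/2})N^{2|\operatorname{Im}t|}$ for imaginary $t$.

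For the cusp forms we apply Mellin inversion in $y$, and then Lemma~\ref{lem:spec}(1) on dyadic ranges of $t_u$. Their contribution is
\[
\ll\cQ^\epsilon\ell^\theta(1+C^{-1/2})\sum_{c\le\cQ^{10}}(X+X^{3/2})\ll\cQ^\epsilon\ell^\theta(C^{1/2}+C^{3/2}).
\]
For the Eisenstein series we sum over $h$ trivially and use Lemma~\ref{lem:eis}. Since $(1+X)\min(X,X^{-1/2})\ll X^{1/2}$, their contribution is
\[
\ll\cQ^\epsilon\sqrt H\sum_{N_1N_2^2\le\cQ^{11}}\frac1{N_1}\bfrac{dC}{N_1N_2^2}^{1/2}\ll\cQ^\epsilon\sqrt{HdC}.
\]
The proposition follows, because $C\le dC=\sqrt{\ell H^3}/K$ and $\theta<\frac14$. \qed

\section{Proof of Proposition \ref{prop:minus}}\label{sec:minus}

Put
\[
D=\sqrt{\frac{\ell H^3}{dK}},\qquad A=\frac DH,\qquad B=\frac DK .
\]
We apply Lemma~\ref{lem:pet}, followed by Poisson summation modulo $c$ in both $h$ and $n$. This gives
\begin{equation}\label{eq:poisson}
\cS^-=2\pi i^{-k}\sqrt{\frac{HK}d}\sum_{(c,d)=1}\ \sum_{a,b\in\mathbb Z}\frac{\fT_{a,b}(c)}{c^3}I_{a,b}\bfrac Dc,
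\end{equation}
where
\begin{align*}
\fT_{a,b}(c)&=\sum_{h\bmod c}\ \sums_{x\bmod c}S\big(\ell h^3\,\overline{dx},1;c\big)\,e\bfrac{ah+bx}c,\\
I_{a,b}(X)&=\iint\frac{G(x,y)}{\sqrt{xy}}J_{k-1}\big(4\pi Xy^{3/2}x^{-1/2}\big)\,e\Big(-X\Big(\frac{ay}A+\frac{bx}B\Big)\Big)\,dx\,dy .
\end{align*}

\subsection{The integral}
Homogeneity shows that $I_{a,b}(D/c)$ can be treated as a smooth weight in $c$.

\begin{lem}\label{lem:I}
For all $j,R\ge0$,
\[
(X\partial_X)^jI_{a,b}(X)\ll_{j,R}\min(X,X^{-1})\Big(1+\min(X,1)\Big(\frac{|a|}A+\frac{|b|}B\Big)\Big)^{-R}.
\]
\end{lem}

\begin{proof}
After the substitution $(x,y)\mapsto(x/X,y/X)$, the variable $X$ occurs only in the factor $X^{-1}G(x/X,y/X)$. Thus $X\partial_X$ has the effect of replacing $G$ by $-(1+x\partial_x+y\partial_y)G$, and we may assume $j=0$.

For $X\le1$ the bound follows from \eqref{eq:J} and integration by parts. For $X>1$, \eqref{eq:J} expresses the integral as $X^{-1/2}$ times a sum of two integrals. Their amplitudes have bounded derivatives, and their phases are
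\[
X\big(\pm2y^{3/2}x^{-1/2}-ay/A-bx/B\big).
\]
If $|a|/A+|b|/B$ exceeds a large constant, we integrate by parts repeatedly. Otherwise the second derivative test in $x$ saves a further factor $X^{-1/2}$.
\end{proof}

\subsection{The complete sum}
Fix $a$ and $b$, and write $\fT=\fT_{a,b}$. Let
\[
t=\ell/d,\qquad v=-tb,\qquad\fD=da^3+27\ell b .
\]
The curve
\[
E:\quad Y^2+aXY+vY=X^3
\]
has discriminant $v^3(a^3-27v)=v^3\fD/d$. If $b\fD\ne0$ it is an elliptic curve over $\mathbb Q$ with good reduction outside $d\ell b\fD$, so its conductor is $O((d\ell b\fD)^2)$. It is modular \cite{BCDT}. We write $L(s,E)=\sum\lambda_E(n)n^{-s}$, normalized to have its center at $\frac12$.

\begin{lem}\label{lem:local}
The function $\fT$ is multiplicative on the integers prime to $d$. Let $p\nmid d$.
\begin{enumerate}
\item If $p\nmid\ell b\fD$, then $\fT(p)=-p^{3/2}\lambda_E(p)$. If $p\nmid\ell$ and $p\mid b\fD$, then $|\fT(p)|\le p$.
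\item If $p\mid b$ or $p\nmid\fD$, then $\fT(p^j)=0$ for all $j\ge2$.
\item In all cases $\fT(p^j)\ll jp^{2j}$ for $j\geq1$, with an absolute implied constant.
\end{enumerate}
\end{lem}

\begin{proof}
Open the Kloosterman sum as $\sum^*_ye((th^3\overline{xy}+y)/c)$, and replace $(h,x)$ by $(hy,xy)$. The sum over $y$ becomes a Ramanujan sum:
\[
\fT(c)=\sum_{h\bmod c}\ \sums_{x\bmod c}S\big(F(h,x),0;c\big),\qquad F(h,x)=th^3+x(1+ah+bx).
\]
This is multiplicative in $c$. Let $N_j$ be the number of solutions of $F\equiv0\pmod{p^j}$ with $p\nmid x$. Then
\begin{equation}\label{eq:TN}
\fT(p)=p(N_1-p+1),\qquad\fT(p^j)=p^j(N_j-pN_{j-1})\quad(j\ge2).
\end{equation}

(1) Suppose $p\nmid\ell b$. The substitution $(X,Y)=(vh,vbx)$ turns $v^2bF$ into $Y^2+aXY+vY-X^3$. The only points of this cubic that $N_1$ omits are $(0,0)$ and the point at infinity. Therefore
\[
\fT(p)=p\big(\#E(\mathbb F_p)-p-1\big).
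\]
This is $-p^{3/2}\lambda_E(p)$ if $p\nmid\fD$. If $p\mid\fD$ the cubic is singular, and has $p$, $p+1$ or $p+2$ points. If $p\mid b$ and $p\nmid\ell$, then $N_1$ is the number of $h$ with $h(1+ah)\not\equiv0$, which is $p-1$ or $p-2$.

(2) Suppose that $F$, $F_h$ and $F_x$ all vanish modulo $p$ at a point with $p\nmid x$. We have
\[
F_x=1+ah+2bx,\qquad3F-hF_h-xF_x=x(2+ah+bx).
\]
Hence $bx\equiv1$ and $ah\equiv-3$, and then $F\equiv0$ gives $tbh^3\equiv1$. It follows that $p\nmid\ell b$ and $p\mid\fD$. In every other case all solutions are non-singular, so that $N_j=pN_{j-1}$ for $j\ge2$ by Hensel's lemma.

(3) Since $F$ is a non-zero polynomial modulo $p$, we have $N_1\le3p$. By \eqref{eq:TN} and the proof of (2), it remains to show that $N_j\ll jp^j$ when $p\nmid\ell b$. We have
\[
4bF=(2bx+ah+1)^2-g(h),\qquad g(h)=(ah+1)^2-4tbh^3 .
\]
For given $h$ there are thus $O((g(h),p^j)^{1/2})$ values of $x$ modulo $p^j$. Hence
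\begin{equation}\label{eq:Nj}
N_j\ll p^j\sum_{i=0}^jp^{i/2}\operatorname{meas}\{h\in\mathbb Z_p:|g(h)|_p\le p^{-i}\}.
\end{equation}
Put $\psi=3g-2hg'+\frac12h^2g''=2ah+3$. Then $\psi^2+2\psi-4(3g-hg')=3$. So at each $h\in\mathbb Z_p$, one of $g$, $g'$ and $\frac12g''$ has absolute value at least $|3|_p$. Factor $g(h)=-4tb\prod_{n=1}^3(h-r_n)$ over $\overline{\mathbb Q}_p$. It follows that $\max_n|h-r_n|_p\ge|3|_p$, and therefore
\[
|g(h)|_p\ge|12|_p\min_n|h-r_n|_p^2 .
\]
The measure in \eqref{eq:Nj} is consequently $O(p^{-i/2})$, as required.
\end{proof}

\begin{lem}\label{lem:dirichlet}
Assume GRH, and let $\mathcal Z(s)=\sum_{(c,d)=1}\fT(c)c^{-3/2-s}$.
\begin{enumerate}
\item If $\fD\ne0$ or $b=0$, then $\mathcal Z(s)$ is holomorphic for $\re s>\frac12$. For $\re s\ge\frac12+\epsilon$ it is $\ll(d\ell(1+|a|+|b|)|s|)^\epsilon$.
\item If $\fD=0$, then $\sum_{(c,d)=1}|\fT(c)|c^{-5/2-\epsilon}\ll\ell^\epsilon$.
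\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:local}(3), every Euler factor of $\mathcal Z(s)$ converges absolutely and is $O(1)$ for $\re s\ge\frac12+\epsilon$. Suppose $b\fD\ne0$. The factor at $p\nmid d\ell b\fD$ is
\[
1-\lambda_E(p)p^{-s}=L_p(s,E)^{-1}\big(1-p^{-2s}L_p(s,E)\big).
\]
So $\mathcal Z(s)L(s,E)$ is holomorphic and $O(|d\ell b\fD|^\epsilon)$ in that half-plane, and (1) follows from \eqref{eq:lind}. If $b=0$, the factor at $p\nmid d\ell$ is $1+O(p^{-1-\epsilon})$ by parts (1) and (2) of Lemma~\ref{lem:local}, which again gives (1). For the series in (2), the factor at $p\nmid d\ell$ is $1+O(p^{-3/2}+p^{-1-2\epsilon})$ by parts (1) and (3).
\end{proof}

\subsection{Conclusion of the proof}
Apply a smooth dyadic partition $c\asymp C$ in \eqref{eq:poisson}, with $C\ge1$. The ranges $C>\cQ^{10}$ contribute $O(1)$, as we see by using Weil's bound before Poisson summation. For each of the other $O(\log\cQ)$ ranges put
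\[
X=D/C,\qquad X_0=\min(X,1)\le\min(D,1).
\]
By Lemma~\ref{lem:I}, the terms decay rapidly outside $|a|\le A/X_0$, $|b|\le B/X_0$.

Consider first the pairs $(a,b)$ with $\fD\ne0$ or $b=0$. We apply Mellin inversion to the sum over $c$, using the derivative bounds in Lemma~\ref{lem:I} and moving to the line $\re s=\frac12+\epsilon$ in Lemma~\ref{lem:dirichlet}(1). The total contribution of these pairs is at most $\cQ^\epsilon$ times
\begin{align*}
\sqrt{\frac{HK}d}\,\frac{\min(X,X^{-1})}C\Big(1+\frac A{X_0}\Big)\Big(1+\frac B{X_0}\Big)
&=\sqrt{\frac{HK}d}\,\frac{(X_0+A)(X_0+B)}D\\
&\le\sqrt{\frac{HK}d}\,D^{-1/3}+\sqrt{\frac KH}+\sqrt{\frac HK}+\frac D{\sqrt{HK}}\\
&\ll K^{2/3}+\ell^{1/2}HK^{-1}.
\end{align*}

The remaining pairs have $\fD=0$ and $b\ne0$. Here $a\ne0$, and $a$ determines $b$. By Lemmas~\ref{lem:I} and~\ref{lem:dirichlet}(2), they contribute at most $\cQ^\epsilon$ times
\[
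\sqrt{HK}\,\frac{\min(X,X^{-1})}{\sqrt C}\cdot\frac A{X_0}\le\sqrt{\frac{HK}D}\,A=\sqrt{\frac{KD}H}\le(\ell HK)^{1/4}.
\]
This proves Proposition~\ref{prop:minus}. \qed

\end{document}
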